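\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Wg}{\mathrm{Wg}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\mmu}{\boldsymbol{\mu}}
\newcommand{\uu}{\mathbf{u}}

\begin{document}

{\large \bfseries Giant cycles and the critical window for monotone walks on the symmetric group}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\emph{Abstract.} A product of independent random transpositions in $S_d$ acquires giant cycles after $d/2$ steps. Monotone walks are sequences of transpositions whose larger entries weakly increase, and their generating series is the unitary Weingarten function. We prove that a uniformly random monotone walk acquires giant cycles after $(2\log 2-1)d$ steps, and that these cycles follow the Poisson--Dirichlet law. Correspondingly, the mass of the Weingarten function of $U(N)$ in degree $d$ undergoes a phase transition at $d=N/2$. We also determine the limiting cycle structure in the critical window, in terms of intersection numbers on moduli spaces of curves.

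\bigskip
\hrule

\tableofcontents
\setlength{\parskip}{6pt}

\section{Introduction} \label{sec:intro}

The random transposition walk on the symmetric group $S_d$ multiplies together $m$ independent uniform transpositions. Its cycles have logarithmic length when $m/d$ stays below $1/2$. Berestycki and Durrett conjectured that giant cycles appear beyond this point~\cite{BD}. Schramm proved that they do, and that their relative lengths follow the Poisson--Dirichlet law $\mathrm{PD}(1)$. He also asked for the cycle structure near the transition~\cite{Sch}.

A \emph{monotone walk} is a sequence of transpositions $(a_1~b_1),\ldots,(a_m~b_m)$ with $a_i<b_i$ and $b_1\le\cdots\le b_m$. Novak and Matsumoto showed that these walks are counted by the Weingarten function $\Wg_N$, which computes polynomial integrals over the unitary group $U(N)$~\cite{Col,Nov,MN}. Their enumeration runs closely parallel to that of unrestricted walks~\cite{GGN1,GGN2,DDM}.

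In this paper, we answer both of the questions above for monotone walks. To our knowledge, neither has been treated before. The known results on giant cycles concern walks with independent, identically distributed steps~\cite{Sch,Ber,BK}, and the steps of a monotone walk are neither. Asymptotic work on monotone walks has dealt with a prescribed endpoint. Bellin~\cite{Bel} and Barazer and Louf~\cite{BL} study walks that end at a full cycle. Collins and Matsumoto~\cite{CM} and Nissim~\cite{Nis} give uniform asymptotics for $\Wg_N$ in degree $d$, which reach $d=o(N^{2/3})$. The phenomena described here occur when $d$ is proportional to $N$.

We consider two probability measures on monotone walks in $S_d$. The measure $\UU_{d,m}$ is uniform on the walks of length $m$. For an integer $N\ge d$, the measure $\PP_{d,N}$ allows all lengths and gives a walk of length $m$ a probability proportional to $N^{-m}$. Under $\PP_{d,N}$, the product of the transpositions equals $\sigma$ with probability proportional to $|\Wg_N(\sigma)|$. Write $\ell_1\ge\ell_2\ge\cdots$ for the cycle lengths of the product, and define
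\[
c(t)=-\frac{\log(1-t)}{t}-1 \qquad\text{for } 0<t<1.
\]
This function increases from $0$ to $\infty$, and $c(\frac12)=2\log2-1$.

\begin{theorem} \label{thm:giant}
Fix $0<t<1$ and let $d\to\infty$. Sample a monotone walk from $\PP_{d,N}$ with $d/N\to t$, or from $\UU_{d,m}$ with $m/d\to c(t)$.
\begin{itemize}
\item If $t<\frac12$, then $\ell_1\le 5(1-2t)^{-2}\log d$ with probability tending to one.
\item If $t=\frac12$, then $\ell_1/d\to0$ in probability.
\item If $t>\frac12$ and $\rho=2-\frac1t$, then $\frac{1}{\rho d}(\ell_1,\ell_2,\ldots)$ converges in distribution to $\mathrm{PD}(1)$.
\end{itemize}
\end{theorem}

Here and below, convergence of random sequences refers to their finite-dimensional distributions.

Near the transition, it is best to group the cycles according to the \emph{orbits} of the subgroup generated by the transpositions. An orbit with $K$ points and $n$ cycles carries $K+2g-2+n$ transpositions, for an integer $g\ge0$ called its \emph{genus}. Let $\mathcal S$ be the space of pairs $(g,\uu)$, where $g\ge0$ and $\uu=(u_1,\ldots,u_n)$ is an unordered tuple of non-negative reals with positive sum $|\uu|$. We give it the topology of a disjoint union over $g$ and $n$. Define a measure $\nu$ on $\mathcal S$ by
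\[
\int\varphi\,\dd\nu=\sum_{g=0}^\infty\sum_{n=1}^\infty\frac1{n!}\int_{(0,\infty)^n}\varphi(g,\uu)\,W_{g,n}(\uu)\prod_{i=1}^n\frac{\dd u_i}{\sqrt{2\pi u_i}},
\qquad
W_{g,n}(\uu)=\int_{\overline{\mathcal M}_{g,n}}\prod_{i=1}^n\frac1{1-u_i\psi_i},
\]
with the usual conventions $W_{0,1}(u)=u^{-2}$ and $W_{0,2}(u_1,u_2)=(u_1+u_2)^{-1}$. Finally, set
\[
L=(d^2/2)^{1/3}\qquad\text{and}\qquad F_\lambda(u)=\frac{(u-\lambda)^3+\lambda^3}{6}.
\]

\begin{theorem} \label{thm:critical}
Fix $\lambda\in\mathbb R$ and let $d\to\infty$. Sample a monotone walk from $\PP_{d,N}$ or from $\UU_{d,m}$, where
\[
N=2d-2\lambda L+o(L)\qquad\text{and}\qquad m=(2\log2-1)d+2(1-\log2)\lambda L+o(L).
\]
Represent an orbit with genus $g$ and cycle lengths $\mmu$ by the point $(g,\mmu/L)\in\mathcal S$. These points converge in distribution, for the vague topology, to the unique point process $\Xi_\lambda$ whose factorial moment measures are
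\[
\exp\left[-F_\lambda\big(|\uu^{(1)}|+\cdots+|\uu^{(r)}|\big)\right]\nu^{\otimes r},\qquad\text{for } r\ge1.
\]
Moreover, $\frac1L(\ell_1,\ell_2,\ldots)$ converges in distribution to the decreasing list of all coordinates $u_i$ of all points of $\Xi_\lambda$.
\end{theorem}

The function $F_\lambda$ is the one that governs the component sizes of the critical Erd\H{o}s--R\'enyi graph, in the description of Janson and Spencer~\cite{JS}. The measure $\nu$ also records how each orbit divides into cycles. Theorem~\ref{thm:giant} rests on an exact formula, valid for all $d\le N$, which has further consequences. It gives a central limit theorem for the total length of the long cycles, and a closed form for the density of cycles in the critical window --- see Propositions~\ref{pro:clt} and~\ref{pro:density}.

The paper is organised in the following way.
\begin{itemize}
\item In Section~\ref{sec:walks}, we recall the link between monotone walks and the Weingarten function, and collect the results on monotone Hurwitz numbers that we need.
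\item In Section~\ref{sec:transfer}, we show that limit laws for $\PP_{d,N}$ pass to $\UU_{d,m}$.
\item In Section~\ref{sec:giant}, we express the law of the product as a mixture of uniform measures on Young subgroups and prove Theorem~\ref{thm:giant}.
\item In Section~\ref{sec:critical}, we bound the size and topology of critical orbits and prove Theorem~\ref{thm:critical}.
\item In Section~\ref{sec:applications}, we derive the two consequences mentioned above and describe the Weingarten function when $N-d$ is bounded.
\end{itemize}

\section{Monotone walks} \label{sec:walks}

\subsection{Definition and the Weingarten function}

We write $|\tau|$ for the length of a monotone walk $\tau$, and $\sigma$ for the product of its transpositions. Throughout, $N\ge d$ and $M=N-d$. There are $b-1$ transpositions with larger entry $b$, so
\begin{equation} \label{eq:total}
\sum_\tau N^{-|\tau|}=\prod_{b=1}^d\Big(1-\frac{b-1}{N}\Big)^{-1}=\frac{N^d\,M!}{N!}.
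\end{equation}

\begin{definition}
The measure $\PP_{d,N}$ assigns probability $\frac{N!}{M!}N^{-d-|\tau|}$ to each monotone walk $\tau$ in $S_d$.
\end{definition}

Call the transpositions with larger entry $b$ the \emph{$b$th segment} of the walk. Under $\PP_{d,N}$ the $d$ segments are independent, and the length $G_b$ of the $b$th segment is geometric:
\begin{equation} \label{eq:geometric}
\PP(G_b\ge j)=\Big(\frac{b-1}{N}\Big)^j.
\end{equation}

Let $J_b=(1~b)+\cdots+(b-1~b)$ be the Jucys--Murphy elements. The Weingarten function satisfies $\sum_\sigma\Wg_N(\sigma)\,\sigma=\prod_{b=1}^d(N+J_b)^{-1}$ for $N\ge d$~\cite{Nov,MN}. All walks with a given product have lengths of the same parity. Expanding the geometric series therefore gives $\sum_\sigma|\Wg_N(\sigma)|\,\sigma=\prod_b(N-J_b)^{-1}$.

For a partition $\kappa$ of $d$, let $\chi^\kappa$ be the irreducible character, $f^\kappa$ its degree, and $\mathrm{ct}(\square)$ the content of a box. A symmetric function of $J_1,\ldots,J_d$ acts in the representation $\kappa$ by its value at the contents. Hence the law of the product is
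\begin{equation} \label{eq:law}
\PP_{d,N}(\sigma)=\frac{N!}{M!}\,|\Wg_N(\sigma)|=\binom Nd\sum_{\kappa\vdash d}\frac{f^\kappa\,\chi^\kappa(\sigma)}{\prod_{\square\in\kappa}(N-\mathrm{ct}(\square))}.
\end{equation}

\subsection{Monotone Hurwitz numbers}

Consider the monotone walks on $|\mmu|$ points that have a single orbit, of genus $g$, and whose cycles are labelled and have lengths $\mmu=(\mu_1,\ldots,\mu_n)$. Their number divided by $|\mmu|!$ is the \emph{monotone Hurwitz number} $\vec H_{g,n}(\mmu)$. The first part of the next statement is due to Goulden, Guay-Paquet and Novak~\cite{GGN1,GGN2}. The second is due to Do, Dyer and Mathews~\cite[Section 6.1]{DDM}.

\begin{proposition} \label{pro:poly}
We have $\vec H_{g,n}(\mmu)=P_{g,n}(\mmu)\prod_i\binom{2\mu_i}{\mu_i}$, where $P_{0,1}=\frac1{2\mu_1(2\mu_1-1)}$, $P_{0,2}=\frac1{2(\mu_1+\mu_2)}$, and every other $P_{g,n}$ is a polynomial of degree $3g-3+n$. The top homogeneous part of this polynomial is $2^{3g-3+n}W_{g,n}$.
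\end{proposition}

The \emph{type} of an orbit consists of its genus and its unordered cycle lengths. Define a measure $\mathcal H_N$ on types by
\[
\int\varphi\,\dd\mathcal H_N=\sum_{g,n}\frac{N^{2-2g-n}}{n!}\sum_{\mu_1,\ldots,\mu_n\ge1}\vec H_{g,n}(\mmu)\,\varphi(g,\mmu),
\]
and let $w_K(N)$ be the mass that it gives to types with $|\mmu|=K$.

\begin{lemma} \label{lem:moments}
Under $\PP_{d,N}$, the $r$th factorial moment measure of the types of the orbits is $Q_K(d)\,\mathcal H_N^{\otimes r}$, where $K$ is the total size of the $r$ types. Here, $Q_K(d)=0$ for $K>d$, and otherwise
\[
Q_K(d)=\prod_{i=d-K+1}^d\frac{i(N+1-i)}{N^2}.
\]
Furthermore, $4^KQ_K(d)\le e^2$.
\end{lemma}

\begin{proof}
Monotone walks on disjoint sets can be merged into a monotone walk in exactly one way. So a walk with $r$ distinguished orbits of sizes $K_1,\ldots,K_r$ is given by the following data.
\begin{itemize}
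\item The $r$ underlying sets, which can be chosen in $\frac{d!}{(d-K)!\prod K_a!}$ ways.
\item A walk with a single orbit on each set. The weight of these, as a measure on types, is $K_a!\,N^{-K_a}\mathcal H_N$.
\item Any walk on the other $d-K$ points. Their total weight, divided by~(\ref{eq:total}), is $N^{-K}(M+K)!/M!$.
\end{itemize}
The product of these factors is as claimed. The bound follows from $4i(N+1-i)\le(N+1)^2$ and $K\le N$.
\end{proof}

\begin{lemma} \label{lem:trees}
For real $N\ge K$, we have
\[
w_K(N)=\frac NK\sum_T\prod_{v\in T}\Big(1-\frac{|T_v|}{N}\Big)^{-1}.
\]
The sum is over the $\Cat_{K-1}=\frac1K\binom{2K-2}{K-1}$ binary trees with $K-1$ vertices, and $T_v$ is the subtree rooted at $v$.
\end{lemma}

\begin{proof}
Put $\hbar=1/N$ and $Z=\exp\sum_Kw_Kx^K$, regarded as a formal series. The quantum curve of Do, Dyer and Mathews is the equation $x\hbar^2Z''-\hbar Z'+Z=0$~\cite[Theorem 2]{DDM}. Thus $Y=\hbar Z'/Z$ satisfies $Y=1+xY^2+\hbar xY'$. Its coefficients $y_{K-1}=\hbar Kw_K$ obey
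\[
y_0=1\qquad\text{and}\qquad(1-K\hbar)\,y_K=\sum_{a+b=K-1}y_ay_b.
\]
The sum over trees obeys the same recursion, by removal of the root. Both sides of the lemma are series in $\hbar$ with non-negative coefficients, so the identity holds numerically wherever the right side converges.
\end{proof}

\section{Walks of fixed length} \label{sec:transfer}

Conditioning $\PP_{d,N}$ on $|\tau|=m$ gives $\UU_{d,m}$, whatever the value of $N$. Suppose that $d/N\to t\in(0,1)$, and put $v=\frac1t\int_0^t\frac{p\,\dd p}{(1-p)^2}$. By~(\ref{eq:geometric}), the length has mean $\bar m(N)=\sum_{i<d}\frac{i}{N-i}$, and comparison with integrals gives
\begin{equation} \label{eq:mean}
\bar m(N)=d\,c(d/N)+O(1),\qquad \bar m(N)-\bar m(N+1)\to vt,\qquad\Var|\tau|\sim vd.
\end{equation}
The variables $G_b$ have uniformly bounded third moments, and a positive proportion of them have parameter bounded away from $0$. So $|\tau|$ satisfies the classical local central limit theorem~\cite[Chapter VII]{Pet}.

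Define the \emph{core} of a walk by discarding the one-point orbits and the two-point orbits that carry exactly one transposition.

\begin{proposition} \label{pro:transfer}
Let $m/d\to c(t)$, and choose integers $N_0\sim d/t$ with $\bar m(N_0)=m+O(1)$. Let $\varphi_d$ be a function of the core with values in $[0,1]$. Suppose that the mean of $\varphi_d$ under $\PP_{d,N}$ tends to $\alpha$ for every sequence $N=N_0+O(\sqrt d)$. Then its mean under $\UU_{d,m}$ also tends to $\alpha$.
\end{proposition}

\begin{proof}
We first work under $\PP_{d,N_0}$ and show that the discarded orbits smooth out the length. Let $s$ be the number of discarded points. It is at least the number $I$ of one-point orbits. Lemma~\ref{lem:moments} gives $\EE I=N_0Q_1(d)\sim(1-t)d$ and $\EE[I(I-1)]=N_0^2Q_2(d)$, from which $\Var I\le2\EE I$. By Chebyshev's inequality, $s\ge\frac12(1-t)d$ outside an event of probability $O(1/d)$.

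Given the core, the discarded orbits form a partial matching of $s$ points, with weight $1/N_0$ for each pair. The number $Y$ of pairs has probability generating function proportional to
\[
\sum_j\binom s{2j}(2j-1)!!\,\Big(\frac z{N_0}\Big)^j=\prod_i\Big(1+\frac{x_i^2z}{N_0}\Big),
\]
where the $x_i$ are the positive zeroes of the Hermite polynomial $\mathrm{He}_s$. So $Y$ is a sum of independent Bernoulli variables. Since $x_i^2\le4s\le4N_0$ and $\sum x_i^2=\binom s2$, its variance is at least $\binom s2/(25N_0)$. Fourier inversion gives
\[
|\PP(Y=j+1)-\PP(Y=j)|\le\frac1{2\pi}\int_{-\pi}^\pi|\theta|\,e^{-(1-\cos\theta)\Var Y}\,\dd\theta=O\Big(\frac1{\Var Y}\Big).
\]
Now $|\tau|$ is the length of the core plus $Y$. Averaging over the core, we find that
\[
\EE\big[\varphi_d\,\mathbf 1_{|\tau|=j+1}\big]-\EE\big[\varphi_d\,\mathbf 1_{|\tau|=j}\big]=O(1/d)
\]
uniformly in $j$, and likewise with $1$ in place of $\varphi_d$.

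Let $\gamma_d(j)$ be the mean of $\varphi_d$ under $\UU_{d,j}$. For $j=m+O(\sqrt d)$, the local limit theorem shows that $\PP(|\tau|=j)$ has exact order $d^{-1/2}$. Hence $\gamma_d(j+1)-\gamma_d(j)=O(d^{-1/2})$ in that range. Every subsequence therefore has a further subsequence along which $y\mapsto\gamma_d(m+\lfloor y\sqrt d\rfloor)$ converges locally uniformly to a bounded continuous function $\gamma$.

Apply the hypothesis with $N=N_0+\lfloor z\sqrt d\rfloor$. By~(\ref{eq:mean}) and the central limit theorem,
\[
\int_{\mathbb R}(\gamma(y)-\alpha)\,e^{-(y+vtz)^2/2v}\,\dd y=0\qquad\text{for all real } z.
\]
So the two-sided Laplace transform of $(\gamma(y)-\alpha)e^{-y^2/2v}$ vanishes. It follows that $\gamma$ is identically $\alpha$, and hence that $\gamma_d(m)\to\alpha$.
\end{proof}

\begin{corollary} \label{cor:transfer}
It suffices to prove Theorems~\ref{thm:giant} and~\ref{thm:critical} for $\PP_{d,N}$.
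\end{corollary}

\begin{proof}
Orbits with at most two points do not affect the conclusions, so Proposition~\ref{pro:transfer} applies. In Theorem~\ref{thm:giant}, every sequence $N=N_0+O(\sqrt d)$ has $d/N\to t$. In Theorem~\ref{thm:critical}, equation~(\ref{eq:mean}) and $c'(\frac12)=4(1-\log2)$ show that every such sequence has $N=2d-2\lambda L+o(L)$.
\end{proof}

From now on, all walks are sampled from $\PP_{d,N}$.

\section{Giant cycles for monotone walks} \label{sec:giant}

\subsection{Mixtures of Young subgroups}

For a set partition $\pi$ of $\{1,\ldots,d\}$, let $S_\pi$ be the group of permutations that preserve each block. The next result combines two familiar ideas. One is the link between the Weingarten function and inverse Wishart matrices~\cite{GLM,CDO}. The other is the description of the cycles of an ideal Bose gas through its occupation numbers~\cite{Sut}.

\begin{proposition} \label{pro:blocks}
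There is a random set partition $\pi$, whose law is invariant under relabelling, such that a uniform element of $S_\pi$ has the same law as $\sigma$.
\end{proposition}

\begin{proof}
Define a linear functional on symmetric functions of degree $d$ by its values on Schur functions:
\[
\mathcal L(s_\kappa)=\frac{f^\kappa}{\prod_{\square\in\kappa}(N-\mathrm{ct}(\square))}.
\]
Equation~(\ref{eq:law}) reads $\PP_{d,N}(\sigma)=\binom Nd\mathcal L(p_\sigma)$, where $p_\sigma$ is the power sum indexed by the cycle type of $\sigma$.

For $q\ge d$, let $z_1,\ldots,z_q>0$ have joint density proportional to $\prod_{i<j}(z_i-z_j)^2\prod_iz_i^Ne^{-z_i}$. We have $s_\kappa(z_1^{-1},\ldots,z_q^{-1})=\det(z_j^{i-1-\kappa_i})/\det(z_j^{i-1})$, so Andr\'eief's identity gives
\[
\EE\,s_\kappa(z^{-1})=\frac{\det\Gamma(N+i+j-1-\kappa_i)}{\det\Gamma(N+i+j-1)}
=\prod_i\frac{\Gamma(N+i-\kappa_i)}{\Gamma(N+i)}\prod_{i<j}\frac{\kappa_i-\kappa_j+j-i}{j-i}
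=\frac{s_\kappa(1^q)}{\prod_{\square\in\kappa}(N-\mathrm{ct}(\square))}.
\]
The integrals converge because $\kappa_1\le N$. As $q\to\infty$, we have $s_\kappa(1^q)\sim q^df^\kappa/d!$. Hence $\mathcal L(\phi)=\lim_q d!\,q^{-d}\,\EE\,\phi(z^{-1})$ for every symmetric function $\phi$ of degree $d$. In particular, $\mathcal L$ is non-negative on monomial symmetric functions.

Let $\widetilde m_\pi=\sum\prod_{B\in\pi}x_{i_B}^{|B|}$, summed over distinct indices $i_B$. Grouping the terms of $p_\sigma$ by coincidences of indices gives $p_\sigma=\sum_{\pi:\,\sigma\in S_\pi}\widetilde m_\pi$. So we may give $\pi$ the probability $\binom Nd|S_\pi|\,\mathcal L(\widetilde m_\pi)$. These numbers are non-negative, and summing over $\sigma$ shows that their total is one.
\end{proof}

\begin{example}
Take $d=3$, and omit the common denominator $(N+1)(N+2)$. The identity has probability $N^2-2$, each transposition has probability $N$, and each 3-cycle has probability $2$. The partition into singletons has probability $(N-1)(N-2)$, each partition with two blocks has probability $2(N-2)$, and the partition with one block has probability $12$.
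\end{example}

We couple $\sigma$ and $\pi$ as in Proposition~\ref{pro:blocks}. The blocks of $\pi$ are auxiliary objects, and should not be confused with the orbits of the walk. Let $\beta_k$ be the expected number of blocks with at least $k$ elements. A uniform permutation of at least $k$ points has $1/k$ cycles of length $k$ on average. So if $n_k(\sigma)$ denotes the number of $k$-cycles of $\sigma$, then
\begin{equation} \label{eq:beta}
\beta_k=k\,\EE\,n_k(\sigma).
\end{equation}
We compute the right side by the character method of Alon and Kozma~\cite{AK}. The outcome is the formula of Berestycki and Kozma for random transpositions~\cite{BK}, averaged over a random time.

\begin{proposition} \label{pro:exact}
For $1\le k\le d$, we have $\beta_k=S_k+T_k$, where
\[
S_k=\PP\big(\Gamma_{d-k+1}\Gamma'_k>\Gamma'_{M+1}\Gamma_k\big)\qquad\text{and}\qquad
T_k=\Cat_{k-1}\,\frac{d!}{(d-k)!}\,\frac{(M+k)!}{M!}\,\frac{(N-k+1)!}{(N+k)!}.
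\]
The four variables in $S_k$ are independent gamma variables, with unit scale and the indicated shapes.
\end{proposition}

\begin{proof}
The class function $kn_k$ has Frobenius characteristic $p_kh_{d-k}$. By~(\ref{eq:law}) and~(\ref{eq:beta}),
\[
\beta_k=\sum_\kappa\langle p_kh_{d-k},s_\kappa\rangle\,f^\kappa\,r_\kappa,\qquad\text{where}\quad
r_\kappa=\frac{N(N-1)\cdots(N-d+1)}{\prod_{\square\in\kappa}(N-\mathrm{ct}(\square))}.
\]
Work with $q=d+1$ variables. The alternant for $h_{d-k}$ has exponents $l_1=d-k+q-1$ and $l_i=q-i$ for $i\ge2$. Multiplication by $p_k$ produces one term for each $i$, in which $l_i$ is raised by $k$. When this term is non-zero, it corresponds to adding boxes of contents $l_i-q+1,\ldots,l_i-q+k$ to the partition $(d-k)$. By Frobenius' formula for the degree, its signed degree is
\[
\frac{d!}{(d-k)!}\,\frac{l_i!}{(l_i+k)!}\prod_{j\ne i}\frac{l_i+k-l_j}{l_i-l_j}.
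\]
The term $i=1$ has $\kappa=(d)$ and contributes $1$ to $\beta_k$. The terms with $i\ge k+2$ vanish. For $i=a+2$ with $0\le a\le k-1$, put $e=d-k+1+a$. The signed degree and the value of $r_\kappa$ are then
\[
(-1)^a\binom dk\binom{k-1}a\Big(1-\frac ke\Big)\qquad\text{and}\qquad\frac{(M+1)\cdots(M+k)}{(M+e+1)\cdots(M+e+k)}=\EE\,\xi^e,
\]
where $\xi$ has the law $\mathrm{Beta}(M+1,k)$. Summing over $a$ yields
\[
\beta_k=\EE\bigg[1-k\binom dk\int_0^\xi y^{d-k}(1-y)^{k-1}\,\dd y\bigg]+\binom dk\,\EE\big[\xi^{d-k+1}(1-\xi)^{k-1}\big].
\]
The first term is $\PP(\eta>\xi)$, for an independent variable $\eta$ with law $\mathrm{Beta}(d-k+1,k)$. It equals $S_k$, since $\frac\eta{1-\eta}$ and $\frac\xi{1-\xi}$ are ratios of independent gamma variables. The second term is a beta integral equal to $T_k$.
\end{proof}

To estimate $T_k$, put $D=2d-N-k$. Since $4(d-k+j)(M+j)=(N-k+2j)^2-D^2$, we can write
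\begin{equation} \label{eq:Tproduct}
T_k=(N+k)\,\frac{\Cat_{k-1}}{4^k}\,\prod_{j=1}^{k-1}\frac{N-k+2j}{N-k+2j+1}\,\prod_{j=1}^k\Big(1-\frac{D^2}{(N-k+2j)^2}\Big).
\end{equation}
Together with $\Cat_{k-1}\le4^{k-1}k^{-3/2}$, this gives
\begin{equation} \label{eq:Tbound}
T_k\le Nk^{-3/2}\exp\Big(-\frac{kD^2}{4N^2}\Big).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:giant}}

Put $\rho=2-\frac1t$, which is positive exactly when $t>\frac12$. Suppose that $k\to\infty$ and $k/d\to s\in[0,1)$. Then $(d-k+1)/(M+1)\to(1-s)/(1-\rho)$. By the law of large numbers, $S_k\to1$ if $s<\rho$ and $S_k\to0$ if $s>\rho$. By~(\ref{eq:Tbound}), we have $T_k\to0$ if $s>0$. When $t\ne\frac12$, we also have $T_{k_0}\to0$ for
\[
k_0=\lceil5(1-2t)^{-2}\log d\rceil.
\]

Every cycle lies in a block, so $\PP(\ell_1\ge k)\le\beta_k$. If $t<\frac12$, then $\beta_{k_0}\to0$. If $t=\frac12$, then $\beta_{\lceil\epsilon d\rceil}\to0$ for each $\epsilon\in(0,1)$. This proves the first two assertions.

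Now suppose that $t>\frac12$. For each small $\epsilon>0$, we have
\begin{equation} \label{eq:three}
\beta_{k_0}\to1,\qquad\beta_{\lceil(\rho-\epsilon)d\rceil}\to1,\qquad\beta_{\lceil(\rho+\epsilon)d\rceil}\to0.
\end{equation}
Call a block \emph{large} if it has at least $k_0$ elements, and let $X$ be the number of large blocks. By~(\ref{eq:three}), $\EE X\to1$, and the expected number of large blocks with size outside $[(\rho-\epsilon)d,(\rho+\epsilon)d]$ tends to zero. We claim that $\PP(X=1)\to1$.

Let $V$ be the number of points on cycles of length at least $k_0$. A large block has on average $k_0-1$ points on shorter cycles. It follows that
\begin{equation} \label{eq:VX}
\frac V{\rho d}-X\to0\qquad\text{in probability}.
\end{equation}
On the other hand, $V$ is a function of the independent segments of the walk. Resampling the $b$th segment multiplies $\sigma$ by at most $G_b+G_b'$ transpositions, where $G_b'$ is the new length of that segment. Each multiplication splits one cycle or joins two, and so changes $V$ by at most $2k_0$. The Efron--Stein inequality and~(\ref{eq:geometric}) give
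\[
\Var V\le2k_0^2\sum_{b=1}^d\EE(G_b+G_b')^2=O(d\log^2d).
\]
Together with~(\ref{eq:VX}), this shows that $\PP(X=x_d)\to1$ for some deterministic integers $x_d$. Now $X$ is the sum of a variable bounded by $1/(\rho-\epsilon)$ and a non-negative variable whose mean tends to zero. So $x_d-\EE X\to0$, and the claim follows.

Thus, with probability tending to one, there is one block of size $(\rho+o(1))d$ and all other blocks have fewer than $k_0$ elements. Given $\pi$, the restriction of $\sigma$ to the large block is uniform. The normalised cycle lengths of a uniform permutation converge to $\mathrm{PD}(1)$~\cite{VS}, which proves Theorem~\ref{thm:giant}.

\section{The critical window for monotone walks} \label{sec:critical}

In this section, $N=2d-2\lambda L+o(L)$. Note that $L^3/N^2\to\frac18$.

\subsection{Size and topology of the orbits}

Two estimates are needed to rule out orbits that escape to infinity in $\mathcal S$. We write $|O|$ for the size of an orbit $O$, and $\chi(O)=2g-2+n$ if it has genus $g$ and $n$ cycles.

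\begin{lemma} \label{lem:size}
Fix $C>\max(2,4\lambda+4)$. For all large $d$,
\[
\EE\sum_{|O|\ge CL}\frac{|O|}L\le2Ce^{-C^2/5}.
\]
\end{lemma}

\begin{proof}
We keep $N$ and $L$ fixed and vary the degree. Put $d_1=d+\lceil L\rceil$ and $h(i)=i(N+1-i)$. If $CL\le K\le d'\le d_1$ and $d$ is large, then the choice of $C$ ensures that
\[
h(d')-h(d'-K)=K(N+1-2d'+K)\ge K^2/2.
\]
Since $h(d')\le(N+1)^2/4$, we obtain
\[
\frac{Q_K(d'-1)}{Q_K(d')}=\frac{h(d'-K)}{h(d')}\le\exp\Big(-\frac{2K^2}{(N+1)^2}\Big).
\]
Iterate this at least $L$ times and use $2L^3/N^2\to\frac14$. For large $d$, the result is
\begin{equation} \label{eq:shift}
Q_K(d')\le e^{-(K/L)^2/5}\,Q_K(d_1)\qquad\text{for } K\ge CL\text{ and } 0\le d'\le d_1-L.
\end{equation}

Let $a(d')=\sum_{K\ge CL}w_K(N)Q_K(d')$, where only $K\le d'$ contribute. By Lemma~\ref{lem:moments}, this is the mean under $\PP_{d',N}$ of the number $X$ of orbits of size at least $CL$. We have $Q_{K+K'}(d_1)=Q_K(d_1)Q_{K'}(d_1-K)$. So under $\PP_{d_1,N}$, Lemma~\ref{lem:moments} and~(\ref{eq:shift}) give
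\[
a(d_1)^2-a(d_1)\le\EE[X(X-1)]=\sum_{K\ge CL}w_K(N)\,Q_K(d_1)\,a(d_1-K)\le e^{-C^2/5}a(d_1)^2.
\]
As $e^{-C^2/5}<\frac12$, this forces $a(d_1)\le2$. Finally, apply~(\ref{eq:shift}) with $d'=d$, and use the fact that $ue^{-u^2/5}$ decreases for $u\ge2$.
\end{proof}

\begin{lemma} \label{lem:topology}
For fixed $0<\epsilon<C$, we have $\EE\sum_{\epsilon L\le|O|\le CL}2^{\chi(O)}=O(1)$.
\end{lemma}

\begin{proof}
Inserting the factor $2^{2g-2+n}$ into $\mathcal H_N$ turns it into $\mathcal H_{N/2}$. So the expectation equals $\sum w_K(N/2)\,Q_K(d)$, summed over $\epsilon L\le K\le CL$.

Let $T$ be a uniform binary tree with $K-1$ vertices, and let $\mathrm{ht}(T)$ be its number of levels. Then $\sum_v|T_v|\le K\,\mathrm{ht}(T)$. For $K\le N/4$, Lemma~\ref{lem:trees} gives
\[
w_K(N/2)\le\frac N{2K}\,\Cat_{K-1}\,\EE\exp\Big(\frac{4K\,\mathrm{ht}(T)}N\Big).
\]
There are absolute constants $c_1,c_2>0$ such that $\PP(\mathrm{ht}(T)\ge y\sqrt K)\le c_1e^{-c_2y^2}$ for all $y\ge0$ and all $K$~\cite{ADJ}. Since $K^{3/2}/N$ is bounded, so is the last expectation. Using $4^KQ_K(d)\le e^2$, we find that the sum is $O\big(N\sum_{K\ge\epsilon L}K^{-5/2}\big)=O(1)$.
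\end{proof}

\subsection{Proof of Theorem~\ref{thm:critical}}

We use the method of factorial moments, as Janson and Spencer do for random graphs~\cite{JS}. Intersection numbers enter through the asymptotics of Hurwitz numbers with large parts, as they do in the work of Okounkov and Pandharipande on unrestricted walks~\cite{OP}. Every compact subset of $\mathcal S$ lies in one of the compact sets
\[
\mathcal S(\epsilon,C,\chi_0)=\{(g,\uu):\ \epsilon\le|\uu|\le C,\ 2g-2+n\le\chi_0\}.
\]

First, fix $(g,n)$ and put $\mu_i=\lceil Lu_i\rceil$ for $u_i>0$. We have $4^{-\mu}\binom{2\mu}\mu\le(\pi\mu)^{-1/2}$, and the two sides are asymptotic as $\mu\to\infty$. Proposition~\ref{pro:poly} gives $(2L)^{-(3g-3+n)}P_{g,n}(\mmu)\to W_{g,n}(\uu)$ uniformly for $\epsilon\le|\uu|\le C$, including in the cases $(0,1)$ and $(0,2)$. Since $(2L)^{3/2}\sim N$, it follows that
\[
L^n\,N^{2-2g-n}\,4^{-|\mmu|}\,\vec H_{g,n}(\mmu)\to W_{g,n}(\uu)\prod_{i=1}^n\frac1{\sqrt{2\pi u_i}}.
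\]
In this range, the left side is bounded by a constant multiple of $\prod u_i^{-1/2}$. By dominated convergence, the image of $4^{-|\mmu|}\mathcal H_N$ under $\mmu\mapsto\mmu/L$ converges vaguely to $\nu$.

Second, write
\[
4^KQ_K(d)=\Big(1+\frac1N\Big)^{2K}\prod_{j=0}^{K-1}\Big(1-\frac{(2d-2j-N-1)^2}{(N+1)^2}\Big).
\]
Here $2d-2j-N-1=2(\lambda L-j)+o(L)$. So if $K/L\to u$, then
\[
\log\big(4^KQ_K(d)\big)\to-\frac12\int_0^u(\lambda-y)^2\,\dd y=-F_\lambda(u),
\]
and the convergence is uniform for bounded $u$.

By Lemma~\ref{lem:moments}, these two limits show that the factorial moment measures converge vaguely to those in the theorem. On each compact set, the $r$th factorial moment is at most $e^2$ times the $r$th power of a constant. The method of moments therefore shows that $\Xi_\lambda$ exists, is unique, and is the limit in distribution.

It remains to consider the longest cycles. A cycle of length greater than $\epsilon L$ lies in an orbit of size greater than $\epsilon L$, and an orbit $O$ contains at most $|O|/(\epsilon L)$ such cycles. Consider those that lie in orbits whose points fall outside $\mathcal S(\epsilon,C,\chi_0)$. By Lemmas~\ref{lem:size} and~\ref{lem:topology}, their expected number is, for large $d$, at most
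\begin{equation} \label{eq:escape}
2\epsilon^{-1}Ce^{-C^2/5}+O_{\epsilon,C}(2^{-\chi_0}).
\end{equation}
By Fatou's lemma, the same bound holds for $\Xi_\lambda$. It can be made arbitrarily small by choosing first $C$ and then $\chi_0$. The boundary of $\mathcal S(\epsilon,C,\chi_0)$ is $\nu$-null, so the restrictions of the point processes to this set converge as finite configurations. Hence so do the ordered lists of their coordinates. It follows that the sequence with terms $\max(\ell_i/L,\epsilon)$ converges to its counterpart for $\Xi_\lambda$. Letting $\epsilon\to0$ proves Theorem~\ref{thm:critical}.

\section{Applications} \label{sec:applications}

We write $\Phi$ for the standard normal distribution function.

\subsection{Fluctuations of the long cycles}

\begin{proposition} \label{pro:clt}
Suppose that $d/N\to t\in(\frac12,1)$. Under $\PP_{d,N}$, let $V$ be the number of points on cycles of length at least $5(1-2t)^{-2}\log d$. Then $(V-2d+N)/s_d$ converges to a standard normal variable, where
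\[
s_d^2=\frac{2d(N-d)}{2d-N}.
\]
\end{proposition}

\begin{proof}
Let $B$ be the size of the largest block. The proof of Theorem~\ref{thm:giant} shows that $B-V=O(\log d)$ in probability. It also shows that for $k\ge k_0$,
\[
0\le\beta_k-\PP(B\ge k)\le\EE X-\PP(X\ge1)\to0.
\]
Take $k=\lceil2d-N+ys_d\rceil$, so that $T_k\to0$. The logarithm of $\Gamma_{d-k+1}\Gamma'_k/(\Gamma'_{M+1}\Gamma_k)$ is asymptotically normal, with mean $-(y+o(1))s_d/M$ and variance asymptotic to $\frac2M+\frac2k\sim s_d^2/M^2$. Hence $\PP(B\ge k)=S_k+o(1)\to1-\Phi(y)$.
\end{proof}

\subsection{The density of critical cycles}

Theorem~\ref{thm:critical} expresses the density of cycles as a sum over all moduli spaces. Proposition~\ref{pro:exact} evaluates that sum.

\begin{proposition} \label{pro:density}
The coordinates of the points of $\Xi_\lambda$ have intensity
\[
\bigg[\frac1u\,\Phi\Big(\sqrt u\,\big(\lambda-\tfrac u2\big)\Big)+\frac{e^{-u(\lambda-u/2)^2/2}}{\sqrt{2\pi}\,u^{5/2}}\bigg]\dd u.
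\]
Consequently, for every real $\lambda$ and almost every $u_1>0$,
\[
\sum_{g=0}^\infty\sum_{n=2}^\infty\frac1{(n-1)!}\int_{(0,\infty)^{n-1}}\frac{W_{g,n}(\uu)\,e^{-F_\lambda(|\uu|)}}{\prod_{i=1}^n\sqrt{2\pi u_i}}\,\dd u_2\cdots\dd u_n=\frac1{u_1}\,\Phi\Big(\sqrt{u_1}\,\big(\lambda-\tfrac{u_1}2\big)\Big).
\]
\end{proposition}

\begin{proof}
By the convergence of first moment measures and~(\ref{eq:escape}), the intensity is the vague limit on $(0,\infty)$ of $\sum_k\frac{\beta_k}k\delta_{k/L}$. Let $k/L\to u>0$. The logarithm of $\Gamma_{d-k+1}\Gamma'_k/(\Gamma'_{M+1}\Gamma_k)$ is asymptotically normal, with mean $(2\lambda-u+o(1))N^{-1/3}$ and variance asymptotic to $2/k\sim4N^{-2/3}/u$. So $S_k\to\Phi(\sqrt u\,(\lambda-\frac u2))$. Equation~(\ref{eq:Tproduct}), with $D=(2\lambda-u+o(1))L$, gives
\[
T_k\sim\frac N{4\sqrt\pi\,k^{3/2}}\,e^{-kD^2/N^2}\to\frac{e^{-u(\lambda-u/2)^2/2}}{\sqrt{2\pi}\,u^{3/2}}.
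\]
Both limits hold along every such sequence $k$, and hence locally uniformly in $u$. This proves the first claim.

The known values $\int_{\overline{\mathcal M}_{g,1}}\psi_1^{3g-2}=\frac1{24^gg!}$ give $\sum_gW_{g,1}(u)=u^{-2}e^{u^3/24}$~\cite{FP}. Since $F_\lambda(u)=\frac u2(\lambda-\frac u2)^2+\frac{u^3}{24}$, the points of $\Xi_\lambda$ with $n=1$ account for exactly the second term of the intensity. The points with $n\ge2$ therefore account for the first.
\end{proof}

\subsection{Degree close to the dimension}

As $d$ approaches $N$, the giant cycles cover almost every point. Even so, the normalised Weingarten function does not become uniform.

\begin{proposition}
Fix $M\ge0$ and let $N=d+M$. Let $Y$ be a Poisson variable of mean one, and let $J$ be independent of $Y$, with $\PP(J=j)=\binom{M+j}j2^{-M-j-1}$. As $d\to\infty$, the total variation distance between $\frac{N!}{M!}|\Wg_N|$ and the uniform measure on $S_d$ tends to the distance between the laws of $Y+J$ and $Y$.
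\end{proposition}

\begin{proof}
Let $B$ be the size of the largest block. For fixed $j$ and $d>2j$, at most one block has $d-j$ or more elements. So Proposition~\ref{pro:exact} and~(\ref{eq:Tbound}) give
\[
\PP(d-B\le j)=\beta_{d-j}\to\PP(\Gamma_{j+1}>\Gamma'_{M+1})=\PP(J\le j).
\]
We also have $S_2\to1$ and $T_2=O(1/d)$. Thus $\beta_2\to1$, and with probability tending to one all other blocks are singletons.

Up to an error $o(1)$ in total variation, $\sigma$ is therefore obtained by fixing $J$ uniformly chosen points and permuting the others uniformly. Under this law, the probability of a permutation depends only on its number of fixed points. So the distance to the uniform measure equals the distance between the two laws of that number. These converge to the laws of $Y+J$ and $Y$.
\end{proof}

\end{document}
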